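\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\F}{\mathbb{F}}

\newtheorem{thma}{Theorem}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[A singly exponential modular Jordan theorem]{On finite linear groups in positive characteristic, and a singly exponential Jordan type bound without the classification}
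\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jordan's theorem of 1878 bounds the index of an abelian normal subgroup in a finite complex linear group of degree $n$, and bounds of the form $\exp(n^{2+o(1)})$ have been known for over a century. In characteristic $p>0$ one must also allow for a normal $p$-subgroup and for groups of Lie type. Larsen and Pink proved the resulting analogue of Jordan's theorem without the Classification of Finite Simple Groups, but the best published bound obtained in this way, due to Bajpai and Dona, is doubly exponential in $n^{10}\log n$. We prove, again without the classification, that the index is at most $\exp(O(n^2\log^2n))$, uniformly over all fields. We deduce a lower bound for the proportion of $p$-elements in a finite linear group which does not involve the field. Our main tool is a short proof of the Larsen--Pink inequality by the polynomial method. It applies to sets as well as subgroups, and it replaces the known doubly exponential constant by one which is singly exponential in the dimension and linear in the degree.
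\end{abstract}

\maketitle

\section{Introduction}
One of the oldest general facts about finite linear groups is that, over $\mathbb{C}$, they are close to being abelian. Jordan \cite{Jordan} showed in 1878 that every finite subgroup of $\GL_n(\mathbb{C})$ has an abelian normal subgroup of index bounded in terms of $n$. Bounds of the form $\exp(n^{2+o(1)})$ were found early in the twentieth century by Blichfeldt, Bieberbach and Frobenius (see \cite{Muller} for the history). Collins \cite{CollinsC} later used the Classification of Finite Simple Groups (CFSG) to obtain the optimal bound $(n+1)!$ for $n\ge 71$.

In characteristic $p>0$ there are two further sources of large finite groups: $p$-groups, and the groups in the set $\Lie(p)$ of finite simple groups of Lie type in characteristic $p$. Brauer and Feit \cite{BF} dealt with both by letting the bound depend on the order of a Sylow $p$-subgroup. Weisfeiler \cite{Weis} and Collins \cite{Collinsp} used CFSG to show that these are the only new sources, up to an index which is at most $(n+2)!$ for $n\ge71$. Tracey \cite{Tracey}, also using CFSG, proved an analogue of another kind, in which the proportion of $p$-elements in a subgroup of $\GL_n(q)$ is bounded below in terms of $n$ and $q$.

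Larsen and Pink \cite{LP} proved the structure theorem without CFSG, but gave no explicit bound. Their argument was made explicit by Bajpai and Dona \cite{BD}, who obtained the bound
\[n^{n^{2^{23}n^{10}}}.\]
This is a whole exponential larger than the classical bounds over $\mathbb{C}$. In this paper we remove that exponential, and show that the classical exponent $2+o(1)$ holds over every field. None of our proofs depends on CFSG, or on the Odd Order Theorem.

\begin{thma}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\F$ be a field of characteristic $p>0$, let $n\ge2$, and let $\Gamma$ be a finite subgroup of $\GL_n(\F)$. Then $\Gamma$ has normal subgroups $\Gamma_3\le\Gamma_2\le\Gamma_1$ such that:
\begin{enumerate}[\upshape(i)]
\item $\Gamma_3=O_p(\Gamma)$;
\item $\Gamma_2/\Gamma_3$ is a central $p'$-subgroup of $\Gamma_1/\Gamma_3$;
\item $\Gamma_1/\Gamma_2$ is a direct product of at most $n$ groups in $\Lie(p)$; and
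\item $|\Gamma:\Gamma_1|\le\exp(Cn^2\log^2n)$.
\end{enumerate}
\end{thma}

\noindent We stress that the advance in Theorem \ref{thm:main} is over what was known without CFSG. We do not reach the true order of growth $\exp(O(n\log n))$ given by \cite{Weis,Collinsp}.

Theorem \ref{thm:main} leads to a classification-free estimate of the kind studied in \cite{Tracey}, in which the field plays no role.

\begin{cora}\label{cor:pel}
There is an absolute constant $C'$ with the following property. Let $\Gamma$ be as in Theorem \ref{thm:main}, and let $a(\Gamma)$ be the largest order of an abelian $p'$-subgroup of $\Gamma$. Then the proportion of elements of $\Gamma$ of $p$-power order is at least $\exp(-C'n^2\log^2n)/a(\Gamma)$.
\end{cora}

\noindent Abelian $p'$-groups show that the dependence on $a(\Gamma)$ is best possible. If $\Gamma\le\GL_n(q)$ then $a(\Gamma)<q^n$, so for fixed $n$ we obtain the order of magnitude $q^{-n}$, which is attained by $\GL_n(q)$ itself.

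Theorem \ref{thm:main} will be deduced from a recognition theorem, for which we need some terminology. Let $V$ be a vector space of dimension $n$ over an algebraically closed field $k$ of characteristic $p$. A \emph{classical algebraic group on $V$} is one of $\SL(V)$, $\Sp(V)$ and $\SO(V)$. A \emph{finite classical group on $V$} is a $\GL(V)$-conjugate of one of $\SL_n(q)$, $\SU_n(q^{1/2})$, $\Sp_n(q)$ and $\Omega^\epsilon_n(q)$, with $q$ a power of $p$. Here $\SO(V)$ denotes the connected group, and in the orthogonal cases $n$ is even if $p=2$. We write $\Gamma^\infty$ for the last term of the derived series of a finite group $\Gamma$.

\begin{thma}\label{thm:dense}
There is an absolute constant $c$ with the following property. Let $G$ be a classical algebraic group on $V$, where $n=\dim V\ge100$, and let $\Gamma$ be a finite subgroup of $\GL(V)$ normalising $G$. Suppose that every homogeneous polynomial on $\End(V)$ of degree at most $n^{c\log n}$ which vanishes on $\Gamma$ also vanishes on $G$. Then $\Gamma^\infty$ is a finite classical group on $V$.
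\end{thma}

The doubly exponential growth in \cite{BD} is already present in the \emph{Larsen--Pink inequality} \cite[Theorem 4.2]{LP}, which bounds the number of points of $\Gamma$ on a subvariety. This inequality was extended from subgroups to sets by Breuillard, Green and Tao \cite{BGT} and by Pyber and Szab\'o \cite{PS}. The best explicit general version that we know is due to Bajpai, Dona and Helfgott \cite[Theorem 1.1]{BDH}. For a finite set $A$ generating the rational points of a simple group $G\le\GL_n$ of dimension $D$ over a large enough field, and a subvariety $X$, it reads
\[|A\cap X|\le C_1|A^{C_2}|^{\dim X/D},\qquad C_1=(2D\deg X)^{D^{\dim X}},\quad C_2=n^{n^2+3}.\]
We give a different proof, valid in any characteristic, with $C_1\le D^{\dim X}\deg X$ and $C_2=D^2$.

\begin{thma}\label{thm:LPineq}
Let $G\le\SL(V)$ be a closed connected subgroup of dimension $D\ge1$, and let $A$ be a finite subset of $G$ containing $1$. Suppose that $A$ normalises no closed connected subgroup of $G$ other than $1$ and $G$. Then every nonempty closed subset $X$ of $G$ satisfies
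\[|A\cap X|\le\deg(X)\,\bigl(D!\,|A^{D^2}|\bigr)^{\dim X/D}.\]
\end{thma}

\noindent The hypothesis holds whenever $G$ is simple and $A$ lies in no proper closed subgroup of positive dimension. The linear dependence on $\deg X$ cannot be improved, as one sees by taking $X=A$.

The proof of Theorem \ref{thm:dense} is by induction on $n$. The argument behind Theorem \ref{thm:LPineq} shows that the centraliser in $\Gamma$ of a suitable set of projective involutions has a section which satisfies the hypothesis of Theorem \ref{thm:dense} in dimension at most $9n/10$. The degree drops only by a fixed power of $n$, and there are $O(\log n)$ such steps. This gives a large classical section of $\Gamma$. From it we build classical subgroups of bounded degree, and these are then glued together. We do use the theorem of Larsen and Pink, but only in dimensions below an absolute constant.

Several of the ingredients have precedents. Approximating a linear group by equations of bounded degree is a standard device; see for example \cite{AMP}. Combining B\'ezout's theorem with translation invariance is familiar from the zero estimates of Masser and W\"ustholz \cite{MW} and Philippon \cite{Phil}. The deduction of large centralisers from small conjugacy classes, and the recovery of the field from traces, are ideas from \cite{LP}, while the use of involutions goes back to Brauer and Fowler \cite{BFo}. The gluing is in the spirit of work of Kantor \cite{Kantor} and Hall \cite{Hall}, although we use none of their results. The final reduction follows the pattern of \cite{Asch,Collinsp}.

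The paper is arranged as follows. Section \ref{sec:count} develops the polynomial method and proves Theorem \ref{thm:LPineq}. Section \ref{sec:prim} collects what we need about primitive linear groups. The descent to a smaller dimension is carried out in Section \ref{sec:dense}, and the gluing in Section \ref{sec:glue}. Theorem \ref{thm:dense} is proved in Section \ref{sec:denseproof}, and Theorem \ref{thm:main} and Corollary \ref{cor:pel} in Section \ref{sec:mainproof}. We make no attempt to optimise absolute constants.

\vspace{0.25cm}
\noindent\textbf{Notation}: The symbols $k$, $p$, $V$ and $n$ keep the meanings given above. A \emph{section} of a group is a quotient of a subgroup, $F(\Gamma)$ is the Fitting subgroup of $\Gamma$, and $y^g=g^{-1}yg$. We write $[V,L]$ for the sum of the spaces $(y-1)V$ with $y\in L$, and call it the \emph{support} of $L$. The rank of a group in $\Lie(p)$ is that of the corresponding algebraic group. Degrees of closed subsets of $\SL(V)$ are taken in the affine space $\End(V)$, and the degree of a reducible set is the sum of the degrees of its components. The adjugate of a matrix $g$ is $\adj(g)$.

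\section{Counting points on subvarieties}\label{sec:count}
In this section we prove three short lemmas, which are the source of all our estimates, and deduce Theorem \ref{thm:LPineq}. The characteristic of $k$ is irrelevant here.

For a subset $X$ of $\GL(V)$ and a positive integer $d$, let $\cl_d(X)$ be the set of common zeros in $\GL(V)$ of the homogeneous polynomials of degree $d$ on $\End(V)$ which vanish on $X$.

\begin{lemma}\label{lem:closure}
We have $\cl_{d+1}(X)\subseteq\cl_d(X)$ and $\cl_d(X)\cl_d(Y)\subseteq\cl_d(XY)$. In particular, if $X$ is a subgroup, then $\cl_d(X)$ is a closed subgroup of $\GL(V)$.
\end{lemma}
\begin{proof}
For the first inclusion, multiply a polynomial of degree $d$ by each matrix entry. For the second, let $f$ be homogeneous of degree $d$ and vanish on $XY$. If $x\in X$, then $g\mapsto f(xg)$ vanishes on $Y$, and so on $\cl_d(Y)$. Hence if $h\in\cl_d(Y)$, then $g\mapsto f(gh)$ vanishes on $X$, and so on $\cl_d(X)$. The last assertion follows because a closed submonoid of an algebraic group is a subgroup.
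\end{proof}

The next lemma is a well-known form of B\'ezout's theorem; compare \cite[Section 2]{BD}.

\begin{lemma}\label{lem:bezout}
Let $X$ be a closed subset of an affine space, and let $Y$ be the set of common zeros in $X$ of some polynomials of degree at most $d$, where $d\ge1$. Then
\[\sum_{Y'}\deg(Y')\,d^{\dim Y'}\le\deg(X)\,d^{\dim X},\]
where $Y'$ runs over the irreducible components of $Y$.
\end{lemma}
\begin{proof}
Finitely many of the polynomials define $Y$. Start with the list of components of $X$, and take these polynomials in turn. Replace each member $W$ of the list on which the polynomial is not identically zero by the components of its zero set in $W$. These have dimension $\dim W-1$, and their degrees sum to at most $d\deg W$. So the sum of $\deg(W)d^{\dim W}$ over the list never increases. The final list contains every component of $Y$.
\end{proof}

\begin{lemma}\label{lem:hilbert}
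Let $G\le\SL(V)$ be closed and connected, of dimension $D\ge1$, and let $X$ be a nonempty finite subset of $G$. Let $e$ be the least positive integer with $G\not\subseteq\cl_e(X)$. Then $e^D\le D!\,|X|$.
\end{lemma}
\begin{proof}
The cone $k^*G$ has dimension $D+1$, so some $D+1$ matrix entries are algebraically independent on it. Hence the homogeneous polynomials of degree $j$ span a space of functions on $G$ of dimension at least $\binom{j+D}{D}$. This shows that $e$ exists. For $j=e-1$, restriction to $X$ is injective on this space. Thus $|X|\ge\binom{e-1+D}{D}\ge e^D/D!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LPineq}]
Let $e$ be the integer given by Lemma \ref{lem:hilbert} for the set $A^{D^2}$, and put $Z:=G\cap\cl_e(A)$. It suffices to show that $Z$ is finite, for then Lemma \ref{lem:bezout} gives $|A\cap X|\le|Z\cap X|\le\deg(X)e^{\dim X}$.

Suppose that $Z$ contains an irreducible closed curve $Y$. For $i\ge0$, let $H_i$ be the subgroup generated by the sets $aYY^{-1}a^{-1}$ with $a\in A^i$. It is closed, connected and nontrivial. We have $H_i\le H_{i+1}$, and if equality holds then $A$ normalises $H_i$, so that $H_i=G$. Hence $H_{D-1}=G$.

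Now let $W$ be a nonempty irreducible closed subset of $G$ with $W\ne G$. Then $W$ is not invariant under right multiplication by $H_{D-1}$. So there are $a\in A^{D-1}$ and $y,y'\in Y$ with $Way\neq Way'$. It follows that the closure of $WaY$, which is irreducible, has larger dimension than $W$. Starting from $W=\{1\}$ and repeating this at most $D$ times, we find that $Z^{D^2}$ is dense in $G$. But Lemma \ref{lem:closure} gives $Z^{D^2}\subseteq G\cap\cl_e(A^{D^2})$, which is a proper closed subset of $G$. This is a contradiction.
\end{proof}

\section{Results on primitive linear groups}\label{sec:prim}
We begin this section by recording the results that we quote. We then prove two lemmas about linear groups with a section $\PSL_m(q)$, which will be needed in Section \ref{sec:glue}.

\begin{thm}[{\cite[Theorem 0.2]{LP}}]\label{thm:LP}
For each $n$ there is a constant $J_0(n)$, independent of $k$, such that every finite subgroup $\Gamma$ of $\GL_n(k)$ has normal subgroups $\Gamma_3\le\Gamma_2\le\Gamma_1$ as follows: $\Gamma_3$ is a $p$-group, $\Gamma_2/\Gamma_3$ is an abelian $p'$-group, $\Gamma_1/\Gamma_2$ is a direct product of groups in $\Lie(p)$, and $|\Gamma:\Gamma_1|\le J_0(n)$.
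\end{thm}

The following facts about groups of Lie type are standard, and do not rely on CFSG; see \cite[Chapters 2 and 6]{GLS}. A group in $\Lie(p)$ has soluble outer automorphism group. A group in $\Lie(p)$ of rank $\ell$ embeds in $\PGL_v(k)$ for some $v\le\max\{2\ell+1,248\}$, as does the central quotient of a simple algebraic group of rank $\ell$. Apart from finitely many exceptions, all of rank less than $12$, a quasisimple group $S$ with $S/Z(S)\in\Lie(p)$ is a quotient of $\bar S^F$, where $\bar S$ is a simply connected simple algebraic group and $F$ is a Steinberg endomorphism. By Steinberg \cite{St63}, every irreducible $k\bar S^F$-module extends to a rational $\bar S$-module. Steinberg's tensor product theorem and \cite[Theorem 5.1]{Lubeck} give the following.

\begin{prop}\label{prop:small}
Let $S$ be a simple algebraic group over $k$, or a finite quasisimple group with $S/Z(S)\in\Lie(p)$, of rank $\ell\ge12$. Let $U$ be a nontrivial irreducible $S$-module over $k$, rational in the first case, with $\dim U<\ell^2/2$. Then $U$ is a twist of the natural module by a field or graph automorphism. In particular $\dim U>\ell$, and $S$ induces a classical algebraic group, respectively a finite classical group, on $U$.
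\end{prop}

For a positive integer $w$, set $g(w):=w!\,w^{4\log_2w+2}$. The next lemma is classical.

\begin{lemma}\label{lem:fitting}
Let $P\le\GL_w(k)$ be a finite primitive group. Then every abelian normal subgroup of $P$ is scalar, and $|P:C_P(F(P))|\le g(w)/w!$.
\end{lemma}
\begin{proof}
The first assertion follows from Clifford's theorem. Put $F:=F(P)$ and $Z:=Z(P)=Z(F)$. If $F$ had class $j\ge3$, then the $(j-1)$st term of its lower central series would be abelian, hence scalar, which is absurd. So $F/Z$ is abelian. Representatives for the cosets of $Z$ in $F$ are eigenvectors for the conjugation action of $F$, with distinct characters, so $|F:Z|\le w^2$. Thus $F/Z$ has at most $w^{4\log_2w}$ automorphisms. The automorphisms of $F$ centralising both $Z$ and $F/Z$ form the group $\mathrm{Hom}(F/Z,Z)$, of order at most $w^2$.
\end{proof}

Our first lemma on sections is a variant of an argument of Feit and Tits \cite{FT}.

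\begin{lemma}\label{lem:lift}
Let $Y\le\GL(W)$ be finite, where $\dim W=w$. Suppose that $Y$ has a section $S\cong\PSL_m(q)$, where $q$ is a power of $p$, $m\ge13$, $|S|>g(w)$ and $w<(m-1)^2/2$. Then $Y$ has a subgroup $Y_0$ with $Y_0/O_p(Y_0)\cong\SL_m(q)$, such that every nontrivial $Y_0$-composition factor of $W$ is a twist of the natural module. In particular, $w\ge m$.
\end{lemma}
\begin{proof}
Choose $Y_0\le Y$ minimal with $S$ as a quotient. The kernel $\Phi$ of $Y_0\to S$ is then the Frattini subgroup of $Y_0$. So $\Phi$ is nilpotent, $Y_0$ is perfect, and every proper normal subgroup of $Y_0$ lies in $\Phi$. Hence every nontrivial quotient of $Y_0$ has order greater than $g(w)$.

Let $P$ be the group induced by $Y_0$ on a nontrivial composition factor of $W$. By the last remark, $P$ is primitive, and $P$ centralises $F(P)$ by Lemma \ref{lem:fitting}. So $\Phi$ has central image in $P$. Since $O_p(Y_0)$ is the kernel of the action on the sum of the composition factors, $Y_0/O_p(Y_0)$ is quasisimple, and is therefore a quotient of $\SL_m(q)$. Now apply Proposition \ref{prop:small}.
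\end{proof}

For the rest of the paper we set $r:=10^7$. We also fix an absolute constant $q_*\ge4$ such that $|\PSL_r(q)|>\max\{g(w),J_0(w)\}$ whenever $q\ge q_*$ and $w\le r^2/10$.

\begin{lemma}\label{lem:local}
Let $\Delta\le\GL(W)$ be a finite irreducible group, where $w:=\dim W\le r^2/10$. Suppose that $\Delta$ is generated by semisimple elements $y$ with $\dim[W,y]<r$, and that $\Delta$ has a section $S_0\cong\PSL_r(q)$, where $q\ge q_*$ is a power of $p$. Then $\Delta^\infty$ is a finite classical group on $W$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:lift}, a finite linear group over $k$ with $S_0$ as a section has degree at least $r$. We use this repeatedly.

Suppose that $\Delta$ preserves a decomposition of $W$ into two or more blocks. Since $|S_0|>w!$, the kernel of the action on the blocks has $S_0$ as a section, and so does the group which this kernel induces on some block. The blocks therefore have dimension at least $r$. An element $y$ which moves a block has no nonzero fixed vector in it, so $\dim[W,y]\ge r$. Thus the generators fix every block, contrary to irreducibility. So $\Delta$ is primitive.

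Apply Theorem \ref{thm:LP} to $\Delta$. Then $\Delta_3=1$ and $\Delta_2$ is scalar, so $\Delta_1$ is a central product of $\Delta_2$ and some quasisimple groups of Lie type. Since $|S_0|>|\Delta:\Delta_1|$, one of these, say $S$, has $S_0$ as a section. Its nontrivial irreducible modules have dimension at least $r$. Since $W$ is a homogeneous $\Delta_1$-module and $w<r^2$, no other factor has this property. Hence $S\unlhd\Delta$, and $\Delta$ preserves a decomposition $W=U\otimes U'$, where $U$ is an irreducible $S$-module and $\dim U\ge r$.

Write a generator as $y=y_U\otimes y_{U'}$, with both factors diagonalisable. If $y_{U'}$ had two distinct eigenvalues, then we would have $\dim[W,y]\ge\dim U\ge r$. So every generator is scalar on $U'$, and $\dim U'=1$. Thus $S$ is irreducible on $W$.

Let $\ell$ be the rank of $S$. Embedding $S/Z(S)$ in $\PGL_v(k)$ and taking the preimage in $\SL_v(k)$, we see that $2\ell+1\ge r$. So $w<\ell^2/2$, and $S$ is a finite classical group on $W$ by Proposition \ref{prop:small}. Finally, $C_\Delta(S)$ is scalar and $S$ has soluble outer automorphism group, so $\Delta^\infty=S$.
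\end{proof}

\section{Dense subgroups of classical groups}\label{sec:dense}
Throughout this section and the next, $G$ is a classical algebraic group on $V$, and $n\ge100$. For real $d\ge1$, we say that a subgroup $\Gamma$ of $\GL(V)$ is \emph{$d$-dense in $G$} if $\Gamma$ normalises $G$ and $G\subseteq\cl_{\lfloor d\rfloor}(\Gamma)$. Such a group is irreducible, since it spans $\End(V)$. Our aim here is to show that a finite dense subgroup has a section which is almost as dense in a classical group of smaller dimension.

\begin{lemma}\label{lem:normal}
Let $\Gamma$ be $d$-dense in $G$, with $d\ge n$.
\begin{enumerate}[\upshape(i)]
\item Every subspace of $\End(V)$ invariant under conjugation by $\Gamma$ is invariant under $G$.
\item Every noncentral subgroup $Y$ of $G$ normalised by $\Gamma$ is $d/n$-dense in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
The entries of $\adj(g)yg=\det(g)y^g$ are homogeneous of degree $n$ in $g$, which gives (i). For (ii), let $f$ be homogeneous of degree $j:=\lfloor d/n\rfloor$ and vanish on $Y$. For $y\in Y$, the polynomial $g\mapsto f(\adj(g)yg)$ vanishes on $\Gamma$, and hence on $G$. So the group $\cl_j(Y)$ contains all $G$-conjugates of $Y$, and these generate $G$.
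\end{proof}

\begin{lemma}\label{lem:large}
Let $\Gamma$ be $n$-dense in $G$, and let $M\le\SL(V)$ be a closed connected subgroup which acts irreducibly on $V$ and is normalised by $\Gamma$. Then $M$ is simple of rank greater than $n/3$, and is a classical algebraic group on $V$.
\end{lemma}
\begin{proof}
The group $M$ is semisimple, so its Lie algebra $\mathfrak m\subseteq\End(V)$ contains a nonscalar matrix. By Lemma \ref{lem:normal}(i), $\mathfrak m$ is $G$-invariant. By Schur's lemma $G$ acts nontrivially on $\mathfrak m$, so $\mathfrak m$ has a nonzero weight for a maximal torus of $G$. If $G=\SL(V)$, then the Weyl group orbit of this weight has size $n(n-1)$.

In the other cases, identify $\End(V)$ with $V\otimes V$, and let $v_i\in V$ have weight $\epsilon_i$, where $\epsilon_0=0$. Up to conjugacy and sign, the nonzero weights of $V\otimes V$ are $\epsilon_1+\epsilon_2$, $2\epsilon_1$ and (for $n$ odd) $\epsilon_1$. The last two weight spaces are spanned by $v_1\otimes v_1$, and by $v_1\otimes v_0$ and $v_0\otimes v_1$. Applying a root element for $\epsilon_2-\epsilon_1$, respectively $\epsilon_2$, to a nonzero vector in one of them produces a nonzero component of weight $\epsilon_1+\epsilon_2$. So $\epsilon_1+\epsilon_2$ is always a weight of $\mathfrak m$, and its orbit has size at least $(n-1)(n-3)/2$.

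In all cases $\dim M>n^2/3$. If $M$ were not simple, then it would preserve a tensor decomposition of $V$, giving $\dim M\le n^2/4+4$. So $M$ is simple, and its rank $\ell$ satisfies $3\ell^2\ge\dim M>n^2/3$. Now apply Proposition \ref{prop:small}.
\end{proof}

\begin{cor*}\end{cor*}
\begin{lemma}\label{lem:lieprim}
Let $\Gamma\le G$ be $2n$-dense in $G$. Then every closed subgroup $M$ with $\Gamma\le M<G$ is finite.
\end{lemma}
\begin{proof}
If not, then $M^\circ$ is $2$-dense in $G$ by Lemma \ref{lem:normal}(ii), and is a classical algebraic group on $V$ by Lemma \ref{lem:large}. The condition that a matrix preserves a given bilinear or quadratic form up to a scalar is expressed by homogeneous quadratic equations. So $G$, which is perfect, preserves the form defining $M^\circ$. Hence $G\le M^\circ$, a contradiction.
\end{proof}

The main result of the section is the following.

\begin{prop}\label{prop:descent}
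Suppose that $n$ exceeds a suitable absolute constant, and let $\Gamma\le G$ be finite and $d$-dense in $G$, with $d\ge n^{4001}$. Then there are a $k$-space $U$ with $n/1000\le\dim U\le9n/10$, a classical algebraic group $G_U$ on $U$, and a finite subgroup $\Gamma_U$ of $\SL(U)$, such that $\Gamma_U$ is $d/n^{4000}$-dense in $G_U$ and the image of $\Gamma_U$ in $\PGL(U)$ is a section of $\Gamma$.
\end{prop}
\begin{proof}
For an algebraic group $H$, let $\beta(H)$ be the codimension of a Borel subgroup of $H^\circ$, that is, the number of positive roots of $H^\circ$ modulo its radical. If $E\le H$ is closed, then a Borel subgroup of $E^\circ$ is the identity component of its intersection with a suitable Borel subgroup of $H^\circ$. Hence
\begin{equation}\label{eq:beta}
\beta(H)-(\dim H-\dim E)\le\beta(E)\le\beta(H).
\end{equation}

\emph{Step 1. There is a subset $\Lambda$ of $\Gamma$ such that $H:=C_G(\Lambda)$ satisfies $\beta(H)\ge n^2/500$, and stabilises a subspace of $V$ of dimension between $n/10$ and $9n/10$.}

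The $G$-composition factor of $\End(V)$ of highest weight is self-dual and nontrivial. By Lemma \ref{lem:normal}(i) it is irreducible for $\Gamma/Z(\Gamma)$. A group of odd order has no nontrivial real conjugacy class, and so no nontrivial self-dual irreducible module. Thus there is a nonscalar $t\in\Gamma$ with $t^2$ scalar. Choose $\lambda\in k$ so that $a:=\rk(t-\lambda)$ is minimal. Then $1\le a\le n/2$.

Suppose that $a\ge n/10$, and take $\Lambda:=\{t\}$. Then $H$ stabilises $\im(t-\lambda)$. Moreover, $H^\circ$ modulo its radical has a classical factor with natural module of dimension at least $a-2$. This is clear if $p$ is odd; for $p=2$ see \cite[Sections 4, 7 and 8]{AS} or \cite[Chapters 3 and 4]{LS}. So $\beta(H)\ge(a-2)(a-4)/4\ge n^2/500$.

Suppose that $a<n/10$. For a set $\Lambda$ of $\Gamma$-conjugates of $t$, let $W$ be the sum of the images, and $K$ the intersection of the kernels, of the maps $t'-\lambda$ with $t'\in\Lambda$. If $\Lambda$ is the whole class, then $W=V$. So we may add conjugates one at a time until one of $\dim W$ and $\dim V/K$ first reaches $n/10$. Both are then less than $n/5$, and $H$ stabilises $W$ and $K$. If $G\ne\SL(V)$, then $\lambda=\pm1$ and $K=W^\perp$. In all cases there is a decomposition $V=V_1\oplus V_2$, orthogonal if $G\ne\SL(V)$, with $W\le V_1$, $V_2\le K$ and $\dim V_2\ge3n/5$. The classical group on $V_2$ lies in $H$, so $\beta(H)\ge n^2/500$ by \eqref{eq:beta}.

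\smallskip
\emph{Step 2. Put $\Gamma_\Lambda:=\Gamma\cap H$, $d':=\lfloor d/n^{4000}\rfloor$ and $E:=H\cap\cl_{d'}(\Gamma_\Lambda)$. Then $\beta(E)\ge n^2/1000$.}

Write $D:=\dim G$ and $h:=\dim H$. Let $e$ be the least integer with $G\not\subseteq\cl_e(\Gamma)$, so that $e>d$. The group $\Gamma^+:=G\cap\cl_e(\Gamma)$ is finite, by Lemmas \ref{lem:closure} and \ref{lem:lieprim}.

The set $\{g\in G:\Lambda^g\subseteq\Gamma^+\}$ is defined in $G$ by polynomials of degree $ne$. It is a finite union of cosets $Hg$, each of degree $\deg H$, and there are at least $|\Gamma:\Gamma_\Lambda|$ of them. We apply Lemma \ref{lem:bezout} to this subset of $G$, to the subgroup $E$ of $H$, and to the finite subgroup $E\cap\Gamma^+$ of $E$, which contains $\Gamma_\Lambda$. This gives
\[|\Gamma:\Gamma_\Lambda|\deg H\le\deg(G)(ne)^{D-h},\qquad \deg E\le\deg(H)(d')^{h-\dim E},\qquad |\Gamma_\Lambda|\le\deg(E)e^{\dim E}.\]
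Multiplying these, and using $|\Gamma|\ge(e/D)^D$ from Lemma \ref{lem:hilbert}, we obtain
\[(e/d')^{h-\dim E}\le\deg(G)\,n^DD^D.\]
Now $\deg\SL(V)=n$, and the other classical groups are components of sets defined by quadratic equations. So $\deg G\le2^{n^2}\le n^D$, and the right hand side is at most $n^{4D}$. Since $e/d'\ge n^{4000}$, we get $h-\dim E\le n^2/1000$. The claim follows from \eqref{eq:beta}.

\smallskip
\emph{Step 3. The construction of $\Gamma_U$.}

A simple algebraic group of rank $\ell$ has at most $\ell\max\{\ell,15\}$ positive roots, and $E$ has rank at most $n$. So $E^\circ$ modulo its radical has a simple factor of rank $\ell\ge n/1000$. As $n$ is large, $n<\ell^2/2$. Choose an $E$-composition factor $N$ of $V$, and a homogeneous component $N_1$ of $N$ for $E^\circ$, such that the image of $E^\circ$ in $\GL(N_1)$ has a simple normal subgroup $G_U$ of rank $\ell$. Write $N_1=U\otimes U'$, with $U$ irreducible for $G_U$ and $G_U$ trivial on $U'$. By Proposition \ref{prop:small}, $G_U$ is a classical algebraic group on $U$ and $\dim U>\ell$. By Step 1, $\dim U\le9n/10$.

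The other simple factors of the image of $E^\circ$ act on $U'$, and $\dim U'<\ell$. Hence the stabiliser $E^*$ of $N_1$ in $E$ normalises $G_U$, and each $g\in E^*$ acts on $N_1$ as a product $g_U\otimes g_{U'}$. Let $\Gamma_U$ be the group of all multiples of determinant $1$ of the maps $g_U$ with $g\in\Gamma_\Lambda\cap E^*$. It is finite and normalises $G_U$, and its image in $\PGL(U)$ is a section of $\Gamma$.

Let $f$ be homogeneous of degree $d'$ on $\End(U)$ and vanish on $\Gamma_U$. For $g\in E$, let $g_{11}\in\End(N_1)$ be the diagonal block of $g$ with respect to the decomposition of $N$ into homogeneous components. This is the restriction to $E$ of a linear function on $\End(V)$. For a linear functional $\xi$ on $\End(U')$, the homogeneous polynomial $f((\mathrm{id}\otimes\xi)(g_{11}))$ of degree $d'$ is zero on $E\setminus E^*$, and equals $\xi(g_{U'})^{d'}f(g_U)$ on $E^*$. So it vanishes on $\Gamma_\Lambda$, and hence on $E$. As $\xi$ is arbitrary, $f$ vanishes on $G_U$. Thus $\Gamma_U$ is $d'$-dense in $G_U$.
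\end{proof}

\section{Recognising a classical group from a large section}\label{sec:glue}
Proposition \ref{prop:descent} will provide us with a large classical section of $\Gamma$. The purpose of this section is to show that such a section determines $\Gamma$.

\begin{prop}\label{prop:glue}
There is an absolute constant $q_0$ such that the following holds whenever $n$ exceeds a suitable absolute constant. Let $\Gamma\le G$ be finite and $n^{10}$-dense in $G$. Suppose that $\Gamma$ has a section $\PSL_m(q_1)$, where $m\ge n/3000$ and $q_1\ge q_0$ is a power of $p$. Then $\Gamma^\infty$ is a finite classical group on $V$.
\end{prop}

We keep these hypotheses for the rest of the section. We first explain how density allows us to put conjugates in general position.

Call a property of tuples $(g_1,\dots,g_j)\in G^j$ \emph{$\delta$-generic} if there is a polynomial, homogeneous of degree at most $\delta$ in each $g_i$ and not identically zero on $G^j$, such that the property holds wherever the polynomial is nonzero. Since $G^j$ is irreducible, the conjunction of a $\delta$-generic and a $\delta'$-generic property is $(\delta+\delta')$-generic. Substituting for one variable at a time, we see that an $n^{10}$-generic property holds for some tuple in $\Gamma^j$.

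On $G$ we have $y^g=\adj(g)yg$ and $\det g=1$. So a polynomial of degree $\delta$ in conjugates $y_i^{g_i}$ of fixed matrices can be made homogeneous of degree $n\delta$ in each $g_i$. By considering a minor, we deduce the following. A lower bound on the rank of a matrix with at most $n$ rows, whose entries are polynomials of bounded degree in the $y_i^{g_i}$, is $O(n^2)$-generic as soon as it holds for one tuple.

Call a subgroup $L$ of $G$ \emph{split} if $V=[V,L]\oplus C_V(L)$, and in this case let $\pi_L$ be the projection onto $[V,L]$. If $G\neq\SL(V)$, then this decomposition is orthogonal. A semisimple element $y$ generates a split group, and the corresponding projection $\pi_y$ is a polynomial in $y$. Call idempotents $\pi_0,\dots,\pi_j$ \emph{independent} if $(\sum\pi_i)^2$ has rank $\sum\rk\pi_i$. This implies that $V$ is the direct sum of the spaces $\im\pi_i$ and $\bigcap\ker\pi_i$. So split groups with independent projections generate a split group, whose support is the direct sum of their supports.

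\begin{lemma}\label{lem:generic}
Let $L_0,\dots,L_j$ be nontrivial split subgroups of $G$, with $j$ bounded and $\sum\rk\pi_{L_i}\le n$. Put $g_0:=1$ and $\pi_i:=\pi_{L_i}^{g_i}$. Then the following properties of $(g_1,\dots,g_j)$ are $O(n^2)$-generic:
\begin{enumerate}[\upshape(a)]
\item $\pi_0,\dots,\pi_j$ are independent;
\item $\pi_i\pi_l\ne0$ for all $i$ and $l$.
\end{enumerate}
If both hold, and each $L_i$ is irreducible on its support, then so is $\langle L_0^{g_0},\dots,L_j^{g_j}\rangle$.
\end{lemma}
\begin{proof}
We can choose the $g_i$ so that $\pi_i\pi_l=0$ for $i\ne l$, and then (a) holds. This is clear for $\SL(V)$. In the other cases it follows from Witt's lemma, because nondegenerate subspaces of equal dimension are isometric over $k$ (if $G=\SO(V)$, compose with a reflection preserving the subspace when necessary). Each condition in (b) holds for some tuple, since $G$ spans $\End(V)$. This proves genericity.

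For the last assertion, a nonzero submodule $U$ of $\bigoplus\im\pi_i$ is not centralised by all of the groups $L_i^{g_i}$. So $U$ contains some $\im\pi_i$. By (b), no $L_l^{g_l}$ centralises $U$, so $U$ contains every $\im\pi_l$.
\end{proof}

Call a subgroup $L$ of $\Gamma$ \emph{standard} if it is split and induces a finite classical group on $[V,L]$. Its \emph{degree} is $\dim[V,L]$. Its \emph{type} consists of its family ($\Omega$, $\Sp$, $\SU$ or $\SL$) together with the number $q$ from the definition of a finite classical group. Set $w_0:=2r+2$. We only consider standard subgroups of degree at least $w_0$. Such a group is perfect, its traces generate $\F_q$, and it has a section $\PSL_r(q)$. If $q\ge4$, it is generated by semisimple elements with support of dimension at most $4$. It also contains a standard subgroup of the same type and of degree $w_0$.

\begin{lemma}\label{lem:seed}
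If $q_0$ is large enough, then $\Gamma$ has a standard subgroup of degree $w_0$ with $q\ge q_*$.
\end{lemma}
\begin{proof}
As $n$ is large, Lemma \ref{lem:lift} gives $Y_0\le\Gamma$ with $Y_0/O_p(Y_0)=\SL_m(q_1)$, having $\mu\le3000$ nontrivial composition factors on $V$, all twists of the natural module. Fix $\lambda\in\F_{q_1}^*\setminus\{1\}$, and let $z\in Y_0$ be a $p'$-element mapping to $\diag(\lambda I_r,\lambda^{-1}I_r,I)$. By coprime action, $C_{Y_0}(z)$ maps onto the centraliser of this matrix. Choose $L_0\le C_{Y_0}(z)$ minimal among the subgroups with image $\{\diag(b,b,I):b\in\SL_r(q_1)\}$.

Then $L_0$ is perfect. Its composition factors on $C_V(z)$ are all trivial, so it centralises $C_V(z)$, while its composition factors on $[V,z]$ are all nontrivial. Hence $L_0$ is split, with support $[V,z]$ of dimension $2r\mu$. Let $x_0\in L_0$ be a $p'$-element corresponding to $b=\diag(\lambda,\lambda^{-1},1,\dots,1)$. Its support has dimension $s:=4\mu$. By minimality, the $L_0$-conjugates of $x_0$ generate $L_0$.

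Put $j:=(s+10)^2$. For $g_1,\dots,g_j\in G$, write $x_i:=x_0^{g_i}$, and put $\pi_i:=\pi_{x_i}$ for $0\le i\le j$. We claim that the following properties are $O(n^2)$-generic:
\begin{enumerate}[(1)]
\item $\pi_{L_0},\pi_1,\dots,\pi_j$ are independent;
\item $\pi_0\pi_i\pi_0$ has rank $s$ for each $i$;
\item $\pi_0\mathcal A\pi_0=\pi_0\End(V)\pi_0$, where $\mathcal A$ is the algebra generated by $x_0,\dots,x_j$.
\end{enumerate}
For (1) this is Lemma \ref{lem:generic}, and (2) holds when all $g_i=1$. For (3), choose a classical subgroup $G_1$ of $G$ which contains $x_0$, acts naturally on a subspace $V_1$ of dimension $s+10$, and centralises a complement. The $G_1$-conjugates of $x_0$ generate $G_1$, which is irreducible on $V_1$. So $x_0$ and some $j$ of these conjugates generate $\End(V_1)$ as an algebra, and words of length at most $j$ in them span it. For this tuple, there are $s^2$ such words $\omega$ for which the matrices $\pi_0\omega\pi_0$ are linearly independent. This is a rank condition which implies (3), and the claim follows.

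Choose $g_1,\dots,g_j\in\Gamma$ satisfying (1)--(3), and put $\Delta:=\langle L_0,x_1,\dots,x_j\rangle$. By (1), $\Delta$ is split, and its support $W$ has dimension $2r\mu+js$, which lies between $w_0$ and $r^2/10$. Let $U$ be a nonzero $\Delta$-submodule of $W$. Since $\Delta$ does not centralise $U$, we have $\pi_iU\ne0$ for some $i\ge0$. By (2), $\pi_0$ is injective on $\im\pi_i$, so $\pi_0U\ne0$. By (3), $U$ contains $\im\pi_0$. It therefore contains $[V,L_0]$, and by (2) it contains each $\im\pi_i$. Hence $\Delta$ is irreducible on $W$.

Take $q_0\ge q_*$. By Lemma \ref{lem:local}, $\Delta^\infty$ is standard. It has degree at most $r^2/10$ and has a section $\PSL_r(q_1)$, so its field has order at least $q_*$ if $q_0$ is large enough. Now pass to a standard subgroup of degree $w_0$.
\end{proof}

Order the types first by $q$, and then by $\Omega<\Sp<\SU<\SL$. If $L_1\le L_2$ are standard, then the type of $L_1$ is at most that of $L_2$. Indeed, the traces of $L_1$ lie in the field of $L_2$, and the form defining $L_2$ restricts to a nondegenerate $L_1$-invariant form on the support of $L_1$.

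We now fix a standard subgroup $L$ of $\Gamma$ of degree $w_0$ whose type $\tau$ is as large as possible. Its field $\F_q$ has $q\ge q_*$, by Lemma \ref{lem:seed}. Lemma \ref{lem:local} and the maximality of $\tau$ give:
\begin{equation}\label{eq:max}
\parbox{0.85\textwidth}{If $\Delta\le\Gamma$ is generated by standard subgroups of type $\tau$, is split, and is irreducible on its support, and if this support has dimension at most $r^2/10$, then $\Delta$ is standard of type $\tau$.}
\end{equation}
Let $\Gamma_0$ be the normal closure of $L$ in $\Gamma$. It is perfect, and it is irreducible by Lemma \ref{lem:normal}(ii). Our next lemma extends the field and the form from $L$ to $\Gamma_0$.

\begin{lemma}\label{lem:form}
The group $\Gamma_0$ preserves an $\F_q$-subspace $V_0$ of $V$ with $V=V_0\otimes_{\F_q}k$. Unless $\tau$ is linear, it also preserves a nondegenerate form $\kappa$ on $V_0$. This form is Hermitian if $\tau$ is unitary. Otherwise it is bilinear: alternating if $\tau$ is symplectic or $p=2$, and symmetric in the remaining case.
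\end{lemma}
\begin{proof}
Fix a basis of $V$, let $\rho$ be the resulting matrix representation of $\Gamma$, and write $\rho^{(q)}$ for its twist by the $q$th power map. Let $\rho'$ be $\rho^{(q)}$; or $(\rho^*)^{(q^{1/2})}$, if $\tau$ is unitary; or $\rho^*$, if $\tau$ is symplectic or orthogonal. In each case $\rho$ and $\rho'$ have the same trace on every standard subgroup of type $\tau$. We will show that $\rho$ and $\rho'$ are equivalent on $\Gamma_0$.

Fix $y_0,y_1,y_2\in L$. For $\gamma=(\gamma_1,\gamma_2)\in\Gamma^2$, put
\[\phi(\gamma):=\tr\rho(y_0y_1^{\gamma_1}y_2^{\gamma_2})-\tr\rho'(y_0y_1^{\gamma_1}y_2^{\gamma_2}).\]
By Lemma \ref{lem:generic} and \eqref{eq:max}, there is an $O(n^2)$-generic property $\mathcal P$ of $\gamma$ which implies that $\langle L,L^{\gamma_1},L^{\gamma_2}\rangle$ is standard of type $\tau$, and so that $\phi(\gamma)=0$.

Now $\phi(\gamma)=\xi(v\gamma)$, where $v$ is a vector in a right $\Gamma^2$-module of dimension $2n^4$ (a sum of two copies of $M_n(k)\otimes M_n(k)$) and $\xi$ is a linear functional. Let $\mathcal M$ be the submodule generated by $v$. Choose at most $2n^4$ elements $h_\nu\in\Gamma^2$ such that the vectors $vh_\nu$ span $\mathcal M$. The condition that every $h_\nu\gamma$ satisfies $\mathcal P$ is $O(n^6)$-generic, so it holds for some $\gamma\in\Gamma^2$. Then $\xi$ vanishes on $\mathcal M\gamma=\mathcal M$. Hence $\phi$ is identically zero. We conclude that $\rho$ and $\rho'$ have the same trace on every product of at most three elements of $\mathcal C:=\bigcup_{\gamma\in\Gamma}L^\gamma$.

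Let $\mathcal S$ be the span in $M_n(k)\oplus M_n(k)$ of the pairs $(\rho(y),\rho'(y))$ with $y\in\mathcal C$. The span of $L$ contains $\pi_L\End(V)\pi_L$, and the span of $\mathcal C$ is $G$-invariant by Lemma \ref{lem:normal}(i). Every matrix of rank one lies in a $G$-conjugate of $\pi_L\End(V)\pi_L$. So $\mathcal S$ projects onto the first summand.

Consider the nondegenerate bilinear form on $M_n(k)\oplus M_n(k)$ which pairs $(a,a')$ and $(b,b')$ to $\tr(ab)-\tr(a'b')$. We have shown that both $\mathcal S$ and $\mathcal S\mathcal S$ lie in $\mathcal S^\perp$. As $\dim\mathcal S\ge n^2$, it follows that $\mathcal S=\mathcal S^\perp$ has dimension $n^2$ and is a subalgebra. It is therefore the graph of an algebra automorphism of $M_n(k)$, which is inner. So $\rho$ and $\rho'$ are equivalent on $\Gamma_0$.

The existence of $V_0$ and $\kappa$ now follows by the standard results in \cite[Section 2.10]{KL}. An invariant bilinear form is symmetric or skew-symmetric by Schur's lemma, and for $p=2$ it is alternating by irreducibility. Restricting it to the support of $L$ shows which case occurs.
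\end{proof}

We can now carry out the gluing.

\begin{proof}[Proof of Proposition \ref{prop:glue}]
Call an idempotent in $\End(V_0)$ \emph{admissible} if it is self-adjoint for $\kappa$; there is no condition if $\tau$ is linear. Write $\pi_1\preceq\pi$ if $\pi_1\pi=\pi\pi_1=\pi_1$. The projection of a split subgroup of $\Gamma_0$ is admissible. A standard subgroup $K\le\Gamma_0$ of type $\tau$ is the full classical group of that type on $\pi_KV_0$. It is defined by $\kappa$, except when $p=2$ and $\tau$ is orthogonal. In that case it is defined by the unique $K$-invariant quadratic form $Q_K$ on $\pi_KV_0$ which polarises to $\kappa$.

We need the following observation.
\begin{equation}\label{eq:small}
\parbox{0.85\textwidth}{If $\pi$ is admissible and $y\in\End(V_0)$ has rank at most $v$, then there is an admissible $\pi_1\preceq\pi$ of rank $\min\{4v,\rk\pi\}$ with $\pi_1y=\pi y$ and $y\pi_1=y\pi$.}
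\end{equation}
If there is a form, take a nondegenerate subspace of $\pi V_0$ of that dimension containing the images of $\pi y$ and $\pi y^*$. In the linear case, decompose $\pi V_0$ so that one summand contains $\im\pi y$ and the other lies in $\ker y$.

\smallskip
\emph{Claim. If $\Gamma_0$ has a standard subgroup $K$ of type $\tau$ and degree $w\le n-w_0$, then it has one of type $\tau$ and degree $w+w_0$.}

Put $\pi:=\pi_K$. By Lemma \ref{lem:generic}, there is $\gamma\in\Gamma$ such that $\pi$ and $\pi':=\pi_L^\gamma$ are independent, with $\pi\pi'\ne0$ and $\pi'\pi\ne0$. The split group $\langle K,L^\gamma\rangle$ has projection $\pi+\zeta$, where $\zeta$ is an admissible idempotent of rank $w_0$ and $\pi\zeta=\zeta\pi=0$.

Apply \eqref{eq:small} with $y=\pi'$ and $v=w_0$ to obtain $\pi_1$. Let $K_1\le K$ be the standard subgroup of type $\tau$ with projection $\pi_1$, and put $\Delta:=\langle K_1,L^\gamma\rangle$ and $\eta:=\pi_1+\zeta$. Then $\pi_1\preceq\eta$, and $\pi'\preceq\eta$ by the choice of $\pi_1$. The independence of $\pi$ and $\pi'$ gives $\im\pi_1\cap\im\pi'=0$ and $\ker\pi_1+\ker\pi'=V$. Comparing dimensions, we see that $\Delta$ is split with $\pi_\Delta=\eta$. Also $\pi_1\pi'=\pi\pi'\ne0$ and $\pi'\pi_1=\pi'\pi\ne0$. So $\Delta$ is irreducible on its support, as in Lemma \ref{lem:generic}. Since $\rk\eta\le5w_0$, it is standard of type $\tau$ by \eqref{eq:max}.

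Let $X$ be the classical group of type $\tau$ on $(\pi+\zeta)V_0$, acting trivially on $\ker(\pi+\zeta)$. If $p=2$ and $\tau$ is orthogonal, then $Q_K$ and $Q_\Delta$ both restrict to $Q_{K_1}$, and we define $X$ using their common extension. Thus $K,\Delta\le X$. The group $X$ is generated by its long root elements $u$, and these have $\rk(u-1)\le2$. Applying \eqref{eq:small} to $u-1$, we find an admissible $\pi_2\preceq\pi$ of rank $8$ with
\[u-1=(\pi_2+\zeta)(u-1)(\pi_2+\zeta).\]
Since $\rk\pi_1\ge w_0$, Witt's lemma gives $b\in K$ with $\pi_2^b\preceq\pi_1$. (We may adjust $b$ on the complement of $\pi_2V_0$ in $\pi V_0$ to ensure that it lies in $K$.) As $b$ centralises $\zeta$, the element $u^b$ is a long root element of the classical group on $\eta V_0$, which is $\Delta$. Hence $X=\langle K,\Delta\rangle\le\Gamma_0$, and the claim follows.

\smallskip
Starting from $L$, apply the claim until the degree exceeds $n-w_0$. Then pass to a standard subgroup of type $\tau$ and degree exactly $n-w_0$. This is possible because $w_0$ is even, and $n$ is even if $\kappa$ is alternating. One more application of the claim gives a standard subgroup $K\le\Gamma_0$ of type $\tau$ and degree $n$.

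We show that $K\unlhd\Gamma$. For $\gamma\in\Gamma$, the group $K^\gamma\le\Gamma_0$ is also standard of type $\tau$ and degree $n$. So $K^\gamma=K$, except possibly when $p=2$, $\tau$ is orthogonal and $Q_{K^\gamma}\ne Q_K$. In that case, choose a nondegenerate subspace of $V_0$ of dimension $w_0$ on which these two quadratic forms differ. By \eqref{eq:max}, the corresponding standard subgroups of $K$ and $K^\gamma$ generate a standard subgroup of type $\tau$. Its quadratic form agrees with both $Q_K$ and $Q_{K^\gamma}$ on this subspace, a contradiction.

Thus $K\unlhd\Gamma$. Since $K$ is irreducible and has soluble outer automorphism group, $\Gamma^\infty=K$.
\end{proof}

\section{The proof of Theorem \ref{thm:dense}}\label{sec:denseproof}
It remains to combine Propositions \ref{prop:descent} and \ref{prop:glue}, and to start the induction.

\begin{proof}[Proof of Theorem \ref{thm:dense}]
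Fix an absolute constant $n_0\ge10^5$ such that both propositions hold for $n>n_0$. Put $\Theta(n):=\exp(c\log^2n)$, where $c$ will be chosen large in terms of $n_0$ and $q_0$. We argue by induction on $n$.

By hypothesis, $\Gamma$ is $\Theta(n)$-dense in $G$. The group $k^*G$ has index at most $2$ in the normaliser of $G$ in $\GL(V)$. So the finite group $G\cap k^*\Gamma$ has the same perfect residual as $\Gamma$. It is noncentral in $G$, since otherwise $\Gamma$ would be abelian. By Lemma \ref{lem:normal}(ii) we may replace $\Gamma$ by this group, and assume that $\Gamma\le G$ and that $\Gamma$ is $d$-dense in $G$, where $d:=\Theta(n)/n$.

Suppose first that $n\le n_0$. By the choice of $c$, we may take $d$ to be as large as we please. Apply Theorem \ref{thm:LP}. Then $\Gamma_3=1$, and $\Gamma_2$ is scalar by Lemma \ref{lem:normal}(ii). Lemma \ref{lem:hilbert} shows that $|\Gamma|>nJ_0(n)$, so $\Gamma_1$ has a quasisimple normal subgroup $S$ of Lie type in characteristic $p$. Applying Lemma \ref{lem:normal}(ii) twice, we see that $S$ is $d/n^2$-dense in $G$. So $S$ is irreducible. It is therefore the only quasisimple normal subgroup of $\Gamma_1$, and $S\unlhd\Gamma$.

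By Lemma \ref{lem:hilbert} again, $S$ is too large to be one of the exceptions mentioned in Section \ref{sec:prim}. So Steinberg's theorem gives a simple algebraic subgroup $M$ of $\SL(V)$ which contains $S$ and has the same rank as $S$. By Lemma \ref{lem:large}, applied with $S$ in place of $\Gamma$, this rank exceeds $n/3$. Hence $S$ is a finite classical group on $V$ by Proposition \ref{prop:small}, and $\Gamma^\infty=S$.

Now suppose that $n>n_0$. Let $U$, $G_U$ and $\Gamma_U$ be as in Proposition \ref{prop:descent}. Since $\log^2n-\log^2(9n/10)\ge\frac1{10}\log n$, we have, for $c\ge40010$,
\[d':=d/n^{4000}\ge\Theta(9n/10)\ge\Theta(\dim U).\]
By induction, $\Gamma_U^\infty$ is a finite classical group on $U$, say with field $\F_{q_1}$. It lies in $G_U$, and is $d'/n$-dense in $G_U$ by Lemma \ref{lem:normal}(ii).

In a suitable basis of $U$, the polynomial $x_{11}^{q_1}x_{12}-x_{11}x_{12}^{q_1}$ in the matrix entries vanishes on $\Gamma_U^\infty$. It does not vanish on $G_U$, because it is a product of nonzero linear forms, and $G_U$ is an irreducible variety spanning $\End(U)$. Hence $q_1+1>d'/n$, and so $q_1\ge q_0$ if $c$ is large. Finally, $\Gamma_U^\infty$ has a section $\PSL_m(q_1)$ with $m=\lfloor\dim U/2\rfloor-1\ge n/3000$, and this is also a section of $\Gamma$. Proposition \ref{prop:glue} completes the proof.
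\end{proof}

\section{The proofs of Theorem \ref{thm:main} and Corollary \ref{cor:pel}}\label{sec:mainproof}
We first deal with almost simple groups. If $X$ is almost simple with socle $S$, put $\iota(X):=|X:S|$ if $S\in\Lie(p)$, and $\iota(X):=|X|$ otherwise.

\begin{prop}\label{prop:as}
There is an absolute constant $C_0$ such that every finite almost simple subgroup $X$ of $\PGL_n(k)$ satisfies $\iota(X)\le J(n):=\exp(C_0n^2\log^2n)$.
\end{prop}
\begin{proof}
We use induction on $n$. Since $X$ embeds in $\GL_{n^2}(k)$, Theorem \ref{thm:LP} gives $\iota(X)\le J_0(n^2)$. So, taking $C_0$ large, we may assume that $n>1000$. We may also assume that $J(n)\ge n!$ and $J(n)\ge nJ(n/2)$. Let $S$ be the socle of $X$, and let $\Gamma$ be the preimage of $X$ in $\SL(V)$. The result holds in each of the following situations:
\begin{enumerate}[(a)]
\item $X$ acts on a set of at most $n$ points, with $S$ acting nontrivially;
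\item a subgroup of $X$ of index at most $n$ containing $S$ has a homomorphism to $\PGL_{n'}(k)$ which is nontrivial on $S$, where $n'\le n/2$.
\end{enumerate}
Indeed, both actions are faithful, and in (b) we apply induction.

The preimage of $S$ in $\Gamma$ has a quasisimple derived group, which acts by nonscalar maps on some composition factor of $V$. So by induction we may assume that $\Gamma$ is irreducible. If $\Gamma$ is imprimitive, then (a) holds for the set of blocks, or (b) holds for the stabiliser of a block. So we may assume that $\Gamma$ is primitive.

Put $d:=\lceil n^{c\log n}\rceil$, with $c$ as in Theorem \ref{thm:dense}, and let $E:=\SL(V)\cap\cl_d(\Gamma)$. If $E$ is finite, then Lemma \ref{lem:bezout} gives $|X|\le|E|\le nd^{n^2}\le J(n)$ for large $C_0$.

Suppose then that $M:=E^\circ$ is nontrivial. Since $\Gamma$ is primitive and normalises $M$, the $M$-module $V$ is homogeneous. So $M$ is semisimple, with simple factors $M_1,\dots,M_b$ say. We have $V=U_0\otimes U_1\otimes\dots\otimes U_b$, where $U_i$ is a nontrivial irreducible module for $M_i$ when $i\ge1$, and $M$ is trivial on $U_0$. By (a), we may assume that $S$ normalises every $M_i$. The group $X$ acts projectively on $U_0$, and the normaliser of $M_i$ in $X$ acts projectively on $U_i$. Also, $S$ is nontrivial in at least one of these actions. By (b), we may therefore assume that $M$ is simple and irreducible. Let $\ell$ be its rank.

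Suppose that $\ell\le\max\{11,\sqrt{2n}\}$. The group $X$ acts faithfully on $M$ by conjugation, and a subgroup of index at most $6$ containing $S$ acts by inner automorphisms. This subgroup embeds in $\PGL_{n'}(k)$ with $n'\le\max\{2\ell+1,248\}\le n/2$, so (b) holds.

Otherwise, $M$ is a classical algebraic group on $V$ by Proposition \ref{prop:small}, and $\Gamma$ is $d$-dense in $M$. By Theorem \ref{thm:dense}, $\Gamma^\infty$ is a finite classical group on $V$. So $S\in\Lie(p)$. Up to scalars, the normaliser of $\Gamma^\infty$ in $\GL(V)$ is the corresponding general linear or similarity group over $\F_q$ (see \cite[Section 2.10]{KL}). Hence $|X:S|\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may extend $\F$ to an algebraically closed field $k$. For a finite primitive group $P\le\GL_m(k)$, let $P^\sharp$ be generated by $Z(P)$ and those components of $P$ whose central quotients lie in $\Lie(p)$. We claim that
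\begin{equation}\label{eq:prim}
|P:P^\sharp|\le g(m)J(m).
\end{equation}
Let $S_1,\dots,S_b$ be all the components of $P$. The natural module is homogeneous for their product, and hence for each $S_i$. Let $u_i\ge2$ be the dimension of an irreducible $S_i$-constituent. Then $\prod u_i\le m$, so $b\le\log_2m$ and $\sum u_i^2\le m^2$.

Let $P_0$ be the subgroup of $P$ which centralises $F(P)$ and normalises each $S_i$. It contains $P^\sharp$, and $|P:P_0|\le g(m)$ by Lemma \ref{lem:fitting}. The group $X_i$ of automorphisms of $S_i$ induced by $P_0$ is almost simple, and embeds in $\PGL_{u_i}(k)$. The generalised Fitting subgroup of $P$ contains its centraliser, so $P_0/Z(P)$ embeds in $\prod X_i$. Hence $|P_0:P^\sharp|\le\prod\iota(X_i)\le J(m)$ by Proposition \ref{prop:as}, and \eqref{eq:prim} follows.

Now $\Gamma/O_p(\Gamma)$ acts faithfully on the direct sum of the composition factors of $k^n$. So we may assume that $O_p(\Gamma)=1$ and that $\Gamma$ is completely reducible. Decomposing each irreducible summand into blocks of least dimension, we obtain a decomposition $k^n=V_1\oplus\dots\oplus V_t$, permuted by $\Gamma$, such that the stabiliser of $V_i$ induces a primitive group $P_i$ on $V_i$.

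Let $\Gamma_1$ consist of the elements of $\Gamma$ which fix each $V_i$ and induce an element of $P_i^\sharp$ on it. Let $\Gamma_2$ consist of those which act as a scalar on each $V_i$. Both are normal in $\Gamma$, and $\Gamma_2$ is a central $p'$-subgroup of $\Gamma_1$. Writing $m_i:=\dim V_i$, we obtain from \eqref{eq:prim} that
\[|\Gamma:\Gamma_1|\le n!\prod_{i=1}^tg(m_i)J(m_i)\le\exp(Cn^2\log^2n)\]
for an absolute constant $C$.

Finally, $\Gamma_1/\Gamma_2$ embeds in $\prod P_i^\sharp/Z(P_i)$, which is a direct product of at most $n$ groups in $\Lie(p)$. Its image in each $P_i^\sharp/Z(P_i)$ is normal, and so is a product of some of the simple factors. Thus $\Gamma_1/\Gamma_2$ is a subdirect product of at most $n$ groups in $\Lie(p)$, and is therefore a direct product of such groups.
\end{proof}

We end by returning to $p$-elements. Write $u(X)$ for the number of elements of $p$-power order in a finite group $X$.

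\begin{proof}[Proof of Corollary \ref{cor:pel}]
Let $\Gamma_1$, $\Gamma_2$ and $\Gamma_3$ be as in Theorem \ref{thm:main}. Write $A:=\Gamma_2/\Gamma_3$ and $\Gamma_1/\Gamma_2=S_1\times\dots\times S_b$, with $b\le n$. Then $\Gamma_1/\Gamma_3$ is a central product of $A$ and quasisimple covers $\hat S_i$ of the $S_i$. Since $A$ is a central $p'$-subgroup, $u(\Gamma_1)=|\Gamma_3|\prod u(S_i)$.

We claim that there is an absolute constant $\varepsilon\in(0,1]$ such that each $\hat S_i$ has an abelian $p'$-subgroup $T_i$ whose image in $S_i$ has order at least $\varepsilon|S_i|/u(S_i)$. For the finitely many exceptions in Section \ref{sec:prim}, take $T_i=1$. Otherwise $\hat S_i$ is a quotient of a group $X=\bar S^F$, with $S_i=X/Z(X)$ and $u(S_i)=u(X)$. By theorems of Steinberg (see \cite[Theorems 3.4.1 and 6.6.1]{Carter}), both $u(X)$ and the number of $F$-stable maximal tori of $\bar S$ are equal to $|X|_p^2$. Hence
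\[u(X)=\sum_T\frac{|X|}{|T^F|\,|W_T|},\]
where $T$ runs over the $X$-classes of such tori and $W_T:=N_X(T)/T^F$. The groups $W_T$ are the $F$-centralisers of representatives for the $F$-classes in the Weyl group \cite[Section 3.3]{Carter}, so $\sum_T1/|W_T|=1$. Thus some $T$ satisfies $|T^F|\ge|X|/u(X)$, and we take $T_i$ to be the image of $T^F$.

The group $AT_1\cdots T_b$ is an abelian $p'$-group of order at least
\[\varepsilon^n|A|\prod_{i=1}^b\frac{|S_i|}{u(S_i)}=\varepsilon^n\frac{|\Gamma_1|}{u(\Gamma_1)},\]
and it lifts to $\Gamma$ by the Schur--Zassenhaus theorem. Therefore
\[\frac{u(\Gamma)}{|\Gamma|}\ge\frac{u(\Gamma_1)}{|\Gamma_1|\,|\Gamma:\Gamma_1|}\ge\frac{\varepsilon^n}{a(\Gamma)\,|\Gamma:\Gamma_1|},\]
and the corollary follows from Theorem \ref{thm:main}(iv).
\end{proof}

\end{document}
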